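\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pa}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\oZ}{\overline{\Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\eX}{\mathfrak{X}}
\newcommand{\eo}{\mathfrak{o}}
\newcommand{\Ah}{\mathcal{A}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Lh}{\mathcal{L}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\hO}{\hat{\mathcal{O}}}
\newcommand{\Vh}{\mathcal{V}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\Yh}{\mathcal{Y}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\spec}{\mathrm{spec}\,}
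\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newenvironment{rem}{\par\medskip\noindent{\bf Remark}}{\par\medskip}
\newenvironment{theoremon}{\par\medskip\noindent{\bf Theorem}\it}{\par\medskip}
\newenvironment{proof}{\par\noindent{\bf Proof}}{\hspace*{\fill}$\Box$\par\medskip}
\newenvironment{proofof}{\par\noindent{\bf Proof of}}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Vector bundles of arbitrary slopes on $p$-adic curves:\\
splitting and parallel transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every vector bundle on a $p$-adic curve of positive genus becomes a direct sum of line bundles on the completed universal covering. On the completed limit of all finite coverings, a vector bundle splits if and only if it carries a continuous action of an open subgroup of the Galois group of the function field. This extends the functor of Deninger and Werner to all vector bundles. It also describes all continuous $\C_p$-representations of that Galois group, with no restriction on their ramification.

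\centerline{MSC (2020) 14H60, 14H30, 14G45, 11G20}
\end{abstract}

\section*{Introduction}

A holomorphic vector bundle on the Riemann sphere is a direct sum of line bundles. In positive genus every bundle is given by a factor of automorphy on the universal covering. Narasimhan and Seshadri \cite{NS} showed that for a stable bundle of degree zero this factor can be taken constant and unitary. For a smooth projective curve $X$ over $\oQ_p$, Deninger and Werner \cite{DW1} found a counterpart of the last statement: a bundle on $X_{\C_p}$ with potentially strongly semistable reduction of degree zero has a functorial parallel transport along \'etale paths.

Here we treat all vector bundles, whatever their reduction, degree or instability. We also allow ramification, even at infinitely many points. Let $\Omega$ be an algebraic closure of the function field of $X$, with Galois group $G_X$. Let $\bX$ be the $p$-adically completed limit of the finite coverings of $X$ inside $\Omega$. The rational multiples of a fixed point of $X$ define line bundles $\Oh(\lambda)$ on $\bX$, and
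\[
B=\bigoplus_{\lambda\in\Q}H^0(\bX,\Oh(\lambda))
\]
is a non-negatively graded ring with $B_0=\C_p$ on which $G_X$ acts. By an equivariant bundle we mean a vector bundle on $\bX$ with a continuous semilinear action of $G_X$. Every bundle on $X_{\C_p}$ gives one. Our main result is this.

\begin{theoremon}
{\bf a} A vector bundle on $\bX$ is a direct sum of line bundles $\Oh(\lambda)$ if and only if it admits a continuous semilinear action of an open subgroup of $G_X$. There are bundles of rank two without these properties.

{\bf b} The equivariant bundles form a tensor category equivalent to that of finite free graded $B$-modules with a continuous semilinear $G_X$-action. The category of all vector bundles on $X_{\C_p}$ is a full subcategory, and the Harder--Narasimhan slopes of a bundle are the negatives of the degrees of a basis of its module.

{\bf c} The semistable equivariant bundles of degree zero correspond to the continuous representations of $G_X$ over $\C_p$. Those unramified over an open subset $U\subset X$ have a functorial parallel transport along \'etale paths in $U$, which extends that of Deninger and Werner.

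{\bf d} If $X$ has positive genus, every vector bundle on $X_{\C_p}$ is a direct sum of line bundles already on the completed universal \'etale covering of $X$.
\end{theoremon}

Thus the Harder--Narasimhan polygon is the only invariant of a bundle which survives on $\bX$. The representations of \cite{DW1} belong to the horizontal polygon. Part {\bf d} is restated in terms of models and congruences modulo $p^n$ in theorem \ref{etale}.

We outline the paper and the proof. Section 1 introduces $\bX$ and classifies its line bundles.

In section 2 we show that a semistable bundle of degree zero which is defined over $\oQ_p$ is trivial on $\bX$. Multivalued sections with very small poles span a Galois invariant lattice. We approximate it at the $n$-th level of a Kummer tower, with an error of order $p^{-n}$. At this rate, suitable Frobenius pullbacks of the approximations all live on one curve over $\F_p$, and two of them must nearly agree.

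Section 3 contains the splitting theorem. Modulo $p^N$ any bundle on $\bX$ is algebraic, so that section 2 provides sections modulo $p^N$. As $N$ grows, these either trivialize the bundle or define a subbundle away from a thin set of points. Galois invariance forces certain local degrees to be integers, and this allows us to extend the subbundle across that set. An example shows that the extension can fail without invariance. Parts {\bf b}, {\bf c} and {\bf d} are deduced in section 4.

The construction of \cite{DW1} was extended to strongly semistable reduction of non-zero slope in \cite{DW2} and to higher dimensions in \cite{DW3} and \cite{Wu}. Xu compared it with the $p$-adic Simpson correspondence of Faltings \cite{Fa} and characterized the Higgs bundles of representations by their reduction \cite{Xu1}, \cite{Xu2}. All of these results involve a condition on the reduction. Xu and Zhu \cite{XZ} treat semistable Higgs bundles of rank two and degree zero with non-zero nilpotent field, for a suitable lifting of the curve. They record as open whether semistability suffices for vector bundles. That case is contained in part {\bf c}. We do not discuss the translation of our results into Higgs bundles.

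The form of parts {\bf a} and {\bf b} is modelled on the work of Fargues and Fontaine \cite{FF}. Over finite fields, the counting argument goes back to Lange and Stuhler \cite{LS}, and Brenner \cite{Br} used finite coverings to kill extension classes of non-negative slope. Our local estimates follow the method of Tate \cite{Ta} and Sen \cite{Sen}. For elements of $\C_p$, an approximation with error of order $p^{-n}$ is due to Le Borgne \cite{LB}. The extraction of a destabilizing subbundle from a degenerating sequence imitates Uhlenbeck and Yau \cite{UY}. Line bundles on perfectoid coverings were studied by Heuer \cite{He}, whose results show that part {\bf d} has no equally simple complement over larger base fields: there, line bundles are no longer classified by their degree.

\section{The limit of all coverings}

Let $\eo$ be the ring of integers in $\C_p$. Valuations are normalized by $v(p)=1$, and $|f|=p^{-v(f)}$. For rational $a$, an element of $\oQ_p$ of valuation $a$ is written $p^a$. A {\it covering} is the normalization $Y$ of $X$ in a finite subextension of $\Omega$. We write $\deg Y$ for its degree and $G_Y\subset G_X$ for its group. A {\it model} of $Y$ is a finitely presented, flat and proper $\oZ_p$-scheme $\Yh$ with generic fibre $Y$. Put $\Yh_a=\Yh\otimes\oZ_p/p^a$ for rational $a>0$. We use the following results of \cite{DW1}.

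\begin{itemize}
\item[(A)] The models of all coverings form a cofiltered system in which the semistable ones are cofinal. For these, $H^0(\Yh_a,\Oh)=\eo/p^a$ (corollary 3, lemma 8, proposition 27).
\item[(B)] For semistable $\Yh$ and $n\ge1$, the group $H^1(\Yh_n,\Oh)$ is killed by pullback along a morphism of models which is finite \'etale on the generic fibres (proof of theorem 11).
\item[(C)] A vector bundle on $Y_{\C_p}$ extends to $\Yh_{\eo}$ for some model $\Yh$, and homomorphisms extend up to a power of $p$ (theorem 5, proof of proposition 27).
\item[(D)] A line bundle of degree zero has, on a model of some covering, an extension which is trivial modulo $p$ (theorem 12).
\end{itemize}

Let $Y^{\ad}$ be the projective limit of the special fibres of the models of $Y$, and let $\Oh^+_Y$ be the inductive limit of their structure sheaves. The points of $Y^{\ad}$ are the valuation rings of the function field which dominate $\oZ_p$, and these rings are the stalks of $\Oh_Y^+$. The space $Y^{\ad}$ and the sheaves $\Oh^+_Y/p^a$ are those of the adic space of $Y_{\C_p}$. The generic points of components of semistable models are the points {\it of type 2}. A section of $\Oh_Y^+/p^a$ which vanishes at all of them is zero.

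Define $(\bX,\Oh^+)$ in the same way from the models of all coverings, so that $Y^{\ad}=\bX/G_Y$. Set $\hO^+=\varprojlim\Oh^+/p^n$ and $\hO=\hO^+[1/p]$. The space $\bX$ is quasi-compact and does not change if $X$ is replaced by a covering. Finite locally free $\Oh^+/p^a$-modules, their homomorphisms and their cohomology classes all come from some $\Yh_a$. In particular the cohomology vanishes in degrees $\ge2$.

\begin{defn}
{\bf a} A lattice is a locally free $\hO^+$-module $\Vh$ of finite rank. A vector bundle on $\bX$ is an $\hO$-module of the form $V=\Vh[1/p]$. A subbundle is a locally free submodule which is locally a direct summand.\\
{\bf b} A semilinear action of an open subgroup of $G_X$ on $V$ is continuous if some open subgroup preserves $\Vh$ and, for all $n$, the sections of $\Vh/p^n$ over quasi-compact open sets have open stabilizers.
\end{defn}

Any two lattices in $V$ are commensurable, so that continuity does not depend on $\Vh$. For a subbundle $W$, the sheaf $W\cap\Vh$ is a subbundle of $\Vh$, because locally one Pl\"ucker coordinate of $W$ divides the others. Continuity passes to stable subbundles, quotients and tensor products. For a continuous action and any $n$ there is a covering $Y$ such that $G_Y$ preserves $\Vh$ and such that $\Vh/p^n$, together with its $G_Y$-action, is the pullback of a bundle on $\Yh_n$ for a semistable model $\Yh$ of $Y$. We then say that $\Vh/p^n$ is {\it defined over} $\Yh$.

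By (C), a bundle $E$ on $Y_{\C_p}$ with an extension $\Eh$ gives a lattice $\hat\Eh$, and the bundle $\hat E=\hat\Eh[1/p]$ depends functorially on $E$. It has a continuous $G_Y$-action. Conversely, every bundle on $\Yh_a$ lifts to $\Yh$: descend to a discrete valuation ring, note that there are no obstructions on a curve, and apply the existence theorem of Grothendieck. If $\Vh/p$ is lifted in this way to a bundle with generic fibre $E$, we set
\[
\deg V=\deg E/\deg Y\in\Q\;.
\]
This number can be read off on the special fibre, so the lift is irrelevant. So is the lattice, since the determinants of two lattices differ by a vertical Cartier divisor on some model.

\begin{lemma}\label{lift}
Let $\Vh$ be a lattice of rank $r$ and $V=\Vh[1/p]$.\\
{\bf a} If $\Vh/p^a$ is generated by global sections, then its global sections lift to $\Vh$, and every extension of $\hO$ by $V$ splits.\\
{\bf b} If $\Vh/p^a$ has $r$ global sections whose determinant divides $p^b$ for some $b<a$, then $V$ is trivial.
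\end{lemma}

\begin{proof}
By (A) and (B) we have $H^0(\bX,\Oh^+/p^a)=\eo/p^a$ and $H^1(\bX,\Oh^+/p^a)=0$. In {\bf a}, the sheaf $\Vh/p^a$ is a quotient of a finite free module. Hence its $H^1$ vanishes, and sections lift successively modulo $p^{2a},p^{3a},\ldots$ After multiplication by a power of $p$, an extension of $\hO$ by $V$ comes from an extension of $\hO^+$ by $\Vh$. The section $1$ lifts for the same reason.

In {\bf b}, local lifts of the sections generate a lattice $\Vh'\supset p^b\Vh$ which is independent of the lifts. The sections give a basis of $\Vh'/p^{a-b}$, and this basis lifts by {\bf a}.
\end{proof}

Fix a point $\infty\in X(\oQ_p)$. For $\lambda\in\Q$ the divisor $\lambda\infty$ becomes integral on some covering. It defines a line bundle $\Oh(\lambda)$ of degree $\lambda$ on $\bX$ with a continuous action of $G_X$, and $\Oh(\lambda)\otimes\Oh(\mu)=\Oh(\lambda+\mu)$. We write $V(\lambda)=V\otimes\Oh(\lambda)$.

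\begin{prop}\label{line}
Every line bundle of degree $\lambda$ on $\bX$ is isomorphic to $\Oh(\lambda)$. We have $\Hom(\Oh(\lambda),\Oh(\mu))\neq0$ if and only if $\lambda\le\mu$. In this case every extension of $\Oh(\lambda)$ by $\Oh(\mu)$ splits.
\end{prop}

\begin{proof}
Let $\Vh$ have rank one and degree zero, and lift $\Vh/p$ to a line bundle $\Lh$ on a model. By lemma \ref{lift} and (D), both $\Vh\otimes\hat\Lh^{-1}$ and $\hat\Lh$ are trivial after inverting $p$. This proves the first assertion.

A non-constant $f\in\Omega$ defines a morphism from a model to $\Pa^1_{\oZ_p}$. Pull back the hyperplane bundle along the roots of $f$ and take tensor powers. This gives a globally generated lattice of every degree $\lambda\ge0$, to which lemma \ref{lift} applies. If $\Oh(-\lambda)$ has a non-zero section, then its product with some section of $\Oh(\lambda)$ is a non-zero constant. Then $\Oh(\lambda)$ is trivial and $\lambda=0$.
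\end{proof}

Let $F$ be a complete non-archimedean extension of $\Q_p$. The lemma of Ax \cite{Ax} states that an element $f\in\overline F$ with $v(gf-f)\ge a$ for all $g\in\Gal(\overline F/F)$ satisfies $v(f-f_0)\ge a-p/(p-1)^2\ge a-2$ for some $f_0\in F$. We need a version for sheaves.

\begin{lemma}\label{ax}
Let $R\subset Y^{\ad}$ be open with preimage $\mathbf R\subset\bX$. A $G_Y$-invariant section $f$ of $\Oh^+/p^{n+3}$ on $\mathbf R$ comes modulo $p^n$ from a unique section of $\Oh^+_Y/p^n$ on $R$. If $\Vh/p^{n+3}$ is defined over a model of $Y$, the same holds for its invariant sections and its $G_Y$-stable subbundles on $\mathbf R$.
\end{lemma}

\begin{proof}
Uniqueness is clear, so the question is local near the image of a point $z\in\mathbf R$. If the ideal $\bigcap_ip^i\Oh_z^+$ is non-zero, then the quotient by it is $\oZ_p$, and the germ of $f$ is a constant $f_0$. Otherwise $z$ has a generization which is a valuation $v$ of rank one on $\Omega$. The lemma of Ax for its decomposition group gives a rational function $f_0$ on $Y$ with $v(f-f_0)>n$. In both cases $f\equiv f_0\bmod p^n$ near $z$. By invariance the congruence holds over a neighbourhood of the image of $z$. For subbundles, note that locally on $R$ they are graphs of invariant matrices.
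\end{proof}

\section{Semistable bundles over $\oQ_p$}

This section supplies the algebraic input for the splitting theorem.

\begin{theorem}\label{alg}
Let $E$ be a semistable bundle of degree zero on a covering $Y$, defined over $\oQ_p$. Then $\hat E$ is trivial.
\end{theorem}

The proof requires an estimate for invariant norms and a criterion in terms of Frobenius. We begin with the estimate.

Consider a tower $L_0\subset L_1\subset\ldots$ of finite Galois extensions of a complete field, with union $L_\infty$ and group $\Gamma$. By a {\it normed space} over the tower we mean a finite dimensional $L_0$-vector space $A$ with a $\Gamma$-invariant ultrametric norm on $A_\infty$ which is equivalent to a coordinate norm. Here $A_n=A\otimes L_n$. We are interested in the inequality
\begin{equation}\label{star}
\dist(u,A_n)\le p^{c/p^n}\max_{g\in\Gamma}\dist(gu-u,A_n)
\quad\mbox{for all }u\in A_\infty,\ n\ge0\;.
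\end{equation}

\begin{lemma}\label{dev}
If (\ref{star}) holds for $A=L_0$ with a constant $c_1$, then it holds for every normed space of dimension $r$ with the constant $c_r=(2^r-1)c_1$.
\end{lemma}

\begin{proof}
We use induction on $r$ and suppress factors which can be taken arbitrarily close to $1$. Put $\theta_i=p^{c_i/p^n}$. Choose a hyperplane $A'\subset A$ and $e\in A\setminus A'$, and let $\|\bar e\|$ be the quotient norm of $e$. Take $w\in A'_\infty$ with $\|e+w\|\le\|\bar e\|$. Then $\|gw-w\|\le\|\bar e\|$ for all $g$. By induction there is $e'\in e+A'_n$ with $\|e'\|\le\theta_{r-1}\|\bar e\|$. The projection onto $A'_\infty$ along $e'$ has norm at most $\theta_{r-1}$ and maps $A_n$ to $A_n'$. Hence $\dist(\cdot,A'_n)\le\theta_{r-1}\dist(\cdot,A_n)$ on $A'_\infty$.

Now let $\delta$ exceed the maximum in (\ref{star}). The case of $A/A'$ gives $u=u_0+u_1+u'$ with $u_0\in A_n$, $\|u_1\|\le\theta_1\delta$ and $u'\in A'_\infty$. Then $\dist(gu'-u',A'_n)\le\theta_{r-1}\theta_1\delta$ for all $g$. Therefore $\dist(u',A'_n)\le\theta_{r-1}^2\theta_1\delta=\theta_r\delta$.
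\end{proof}

Let $K/\Q_p$ be finite with prime element $\pi$. After adjoining roots of unity we may assume that $K\cap\Q_p(\mu_{p^\infty})=\Q_p(\mu_{p^m})$ with $m\ge2$, and that the fields $K_n=K(\mu_{p^{m+n}})$ are totally ramified over $K$. Let $\pi_n$ be a prime element of $K_n$. A {\it chart} is an integral affine scheme $U=\spec R$ which is \'etale over $\eo_K[T,T']/(TT'-\pi)$. Let $F$ be the completion of its function field at a generic point of the special fibre, and put $F_n=FK_n(T^{1/p^n})$.

\begin{prop}\label{sen}
For every $r$ there is a constant $c$ with the following property. Let $M\subset\overline F^r$ be a free module of rank $r$ over the valuation ring which is stable under $\Gal(\overline F/F)$. Then for the norm with unit ball $M$ we have
\[
\dist(u,F_n^r)\le p^{c/p^n}\max_g\|gu-u\|\quad\mbox{for all }u\in\overline F^r,\ n\ge0\;.
\]
\end{prop}

\begin{proof}
We first verify the scalar case of (\ref{star}) for three towers.

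Let $Q_n=\Q_p(\zeta_n)$ with $\zeta_n$ of order $p^{m+n}$, and let $\gamma$ raise these roots of unity to the power $1+p^m$. Every $u\in Q_\infty$ is uniquely a sum
\[
u=u_0+\sum_{j>n}\sum_{i=1}^{p-1}u_{ij}\zeta_j^i\;,\qquad u_0\in Q_n,\ u_{ij}\in Q_{j-1}\;,
\]
and $u$ is integral if and only if all coefficients are. Hence $\dist(u,Q_n)$ and $\max|u_{ij}|$ differ by a factor of at most $|\zeta_n-1|^{-1}\le p^{1/p^n}$. The operator $\gamma-1$ replaces $u_{ij}$ by $\omega\gamma(u_{ij})-u_{ij}$, where $\omega=\zeta_j^{ip^m}$ has order $p^j$. Computing $\gamma$ on the prime element $\zeta_{j-1}-1$ shows that
\[
|\gamma w-w|\le|\omega-1|^{p-p^{1-m}}|w|\quad\mbox{for }w\in Q_{j-1}\;.
\]
The exponent exceeds $1$. Thus $\gamma-1$ multiplies $|u_{ij}|$ exactly by $|\omega-1|\ge p^{-1/p^n}$, and (\ref{star}) holds with $c=2$.

Since $K_n=K\otimes_{Q_0}Q_n$, lemma \ref{dev} gives (\ref{star}) for the tower $K_n$.

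An orthonormal basis of $F$ over $K$ remains orthonormal for $FK_j$ over $K_j$. One of $T$ and $\pi/T$ is a unit of $F$ whose residue is not a $p$-th power. Hence the $T^b$ with $b\in\Z[1/p]\cap[0,1)$ form an orthogonal basis of $F_\infty$ over $FK_\infty$. The terms with $b\in p^{-n}\Z$ are controlled by the previous case, using automorphisms which fix all $T^b$. For a generator $\tau$ of $\Gal(F_\infty/FK_\infty)$, the operator $\tau-1$ multiplies each of the other terms by a scalar of absolute value at least $p^{-1/p^n}$. This proves (\ref{star}) for the tower $F_n$.

The residue field of $F_{n+1}$ consists of the $p$-th roots of that of $F_n$, and the prime element $\pi_n$ of $F_n$ is a $p$-th power modulo $p$ in $K_\infty$. So the completion of $F_\infty$ is perfectoid. Consequently every finite Galois extension of $F_\infty$ contains elements $\alpha$ of trace $1$ with $|\alpha|$ arbitrarily close to $1$, see \cite{Sch}. For a large enough extension, $u'=\sum_\sigma\sigma(\alpha u)$ lies in $F_\infty^r$ and satisfies $\|u'-u\|\le|\alpha|\max\|gu-u\|$. Now apply lemma \ref{dev} to $u'$.
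\end{proof}

For $a\le1$ and a power $q>1$ of $p$, let $\Phi_q$ be the $q$-th power map of $\Oh^+/p^a$.

\begin{lemma}\label{lang}
Let $\Mh$ be a bundle of rank $r$ on a model and let $0<2b<a\le1$. Assume that on $\bX$ there is a homomorphism $\Theta:\Mh/p^a\to\Phi_q^*(\Mh/p^a)$ whose determinant divides $p^b$. Then $\hat\Mh[1/p]$ is trivial.
\end{lemma}

\begin{proof}
First let $\Theta$ be an integral matrix with $v(\det\Theta)\le b$ over a complete algebraically closed field $C\supset\C_p$. Consider the system $u^{(q)}=\Theta u$, where $u^{(q)}=(u_1^q,\ldots,u_r^q)$. It is finite and flat of degree $q^r$, and its Jacobian is $-\Theta$ modulo $p$. So it has $q^r$ solutions. By Hensel's lemma, the difference of two distinct solutions has valuation at most $b$, and every solution modulo $p^a$ is congruent modulo $p^{a-b}$ to a true solution.

The same is true for a lift $\Theta^\flat$ of $\Theta\bmod p$ to the tilt of $C$. Hence the solutions of both systems agree modulo $p^{a-b}$. In characteristic $p$ they form an $\F_q$-structure, and the matrix $P$ of a basis satisfies $(\det P)^{q-1}=\det\Theta^\flat$. We conclude that the determinant of $r$ solutions has valuation either $\ge a-b$ or $\le b$, and that the second case occurs.

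In the situation of the lemma, $\Theta$ comes from a model $\Yh$ of a covering $Y$. On small affine open subsets of $\Yh$ choose a basis of $\Mh$ and a lift of $\Theta$. The systems above define finite \'etale coverings of the corresponding affinoids. Over an intersection, congruence modulo $p^{a-b}\Mh$ is an open and closed relation between two such coverings which is bijective on geometric fibres. So they glue to a finite \'etale covering of the analytic curve $Y_{\C_p}$. It is algebraic and defined over $\oQ_p$, hence split by a covering $Y'$. Its sections give $q^r$ global sections of $\Mh/p^{a-b}$ on $Y'^{\ad}$. Choose $r$ of them whose determinant has valuation $\le b$ at one point. By connectedness this holds everywhere, and lemma \ref{lift} {\bf b} applies.
\end{proof}

\begin{proofof} {\bf theorem \ref{alg}}
We may assume that $Y=X$. By proposition \ref{line} we may also assume that $\det E=\Oh$ and that the rank $r$ is at least two. Choose $K$ as above such that these data and $\infty$ are defined over $K$, and such that $X_K$ has a regular semistable model $\eX$ over $\eo_K$ covered by finitely many charts. Let $D$ be the closure of $\infty$ in $\eX$. Let $L$ be the function field of $X_K$ and $H=\Gal(\Omega/L)$. A {\it vertex} of a normal $\eo_K$-model will mean a point of $\bX$ above a generic point of its special fibre.

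\medskip\noindent{\bf I} {\it For every rational $\varepsilon>0$ there is a finite $H$-stable set $S$ spanning $E\otimes\Omega$ whose elements have poles bounded by $\varepsilon\infty$.}

On the bundle of lines in $E$, the tautological class $\xi$ is nef by \cite{Ha}, and $\xi^r=0$. If $f$ is the class of a fibre, then $\xi+\varepsilon f/r$ is ample. A general complete intersection curve for a large multiple of this class, through a prescribed point, gives a line subbundle of $E$ on a covering $Y'$. Its degree is $-\frac{r-1}{r}\varepsilon\deg Y'$. After twisting by $\varepsilon\infty$, some power of it has a non-zero section, and we extract a root over $\Omega$. Do this for $r$ points spanning a fibre of $E$, on a common covering with a point above all of them. The conjugates of the resulting sections form $S$.

For a point $z\in\bX$ of type 2, let $\Lambda_z$ be the $\Oh_z^+$-span of $S$ and put $d(z)=v_z(\det\Lambda_z)$. Let $e_i\in L$ be the elementary symmetric functions of the family $(\det s)_{s\in S^r}$. Then $d(z)=\min_iv_z(e_i)/i$. The function $e_i$ has at most $ir\varepsilon$ poles, and this number bounds the slopes of $v(e_i)$ on the Berkovich curve of $X$. Multiplying $S$ by the conjugates of a constant, we arrange that $d$ vanishes at a chosen vertex of $\eX$. Then
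\begin{equation}\label{flat}
|d(z)|\le C(z)\,\varepsilon\;,
\end{equation}
where $C(z)$ depends only on the $H$-orbit of $z$ and not on $\varepsilon$ or $S$.

\medskip\noindent{\bf II} Let $c$ be a constant as in proposition \ref{sen}, valid for all our charts and all their generic points. Fix $j$ such that $\kappa=p^jv(\pi)>c$. For $p^n\ge\kappa$ put $\varpi_n=\pi_n^{p^j}$. Then $v(\varpi_n)=\kappa/p^n$, and $g\varpi_n/\varpi_n\equiv1\bmod\varpi_n$ for $g\in H$. For a chart $U=\spec R$ let $R_n$ be the ring generated by $R$, $\eo_{K_n}$, $T^{1/p^n}$ and $\pi_n/T^{1/p^n}$. It is finite over $R$. It defines a chart over $\eo_{K_n}$, and so it is regular.

{\it There is an $H$-stable extension $\Mh_n$ of $E$ to the normalization of $\eX$ in a covering which, over each chart, comes from a projective $R_n$-module, and which satisfies}
\begin{equation}\label{sandwich}
\Lambda_z\subset\Mh_{n,z}\subset\varpi_n^{-2r}\Lambda_z\quad\mbox{at the vertices $z$ of $\eX$}\;.
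\end{equation}

Fix a vertex $z$ and let $\|\cdot\|$ be the norm with unit ball $\Lambda_z$. Choose an orthogonal basis $b_1,\ldots,b_r$ which is triangular with respect to a basis of $E\otimes L$. We can scale it so that the leading coefficients are powers of $\varpi_n$ and
\[
|\varpi_n|^{-2(r-i)}\le\|b_i\|<|\varpi_n|^{-2(r-i)-1}\;.
\]
Let $M_z$ be the span of the $b_i$. For $g$ in the decomposition group of $z$ we have $gb_i=\beta b_i+w$. Here $\beta\equiv1\bmod\varpi_n$, and $w$ is a combination of $b_1,\ldots,b_{i-1}$ with $\|w\|\le\|b_i\|$. Hence $gb_i-b_i\in\varpi_nM_z$. In particular $M_z$ is stable, and we can set $M_{gz}=gM_z$ for all $g\in H$.

Since $\kappa>c$, proposition \ref{sen} shows that $M_z$ has a basis over the quotient field of $R_n$, for every chart containing $z$. The sections of $E$ over $R_n[1/p]$ which lie in these $M_z$ form a finite reflexive $R_n$-module $M_U$. It is projective because $R_n$ is regular of dimension two. On a common normal covering the pullbacks of the $M_U$ agree in codimension one, so they glue to $\Mh_n$.

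\medskip\noindent{\bf III} Fix $h$ such that $\eta=(2r^2+2)\kappa/p^h<1/(10r)$, and put $t=p^\eta$. For $n\ge h+4$ write $k=n-h$. The $p^k$-th power map is an isomorphism $\Phi^k:\Oh^+/p^{1/p^k}\to\Oh^+/p$.

{\it There is a regular $\eo_K$-model $\eX'\to\eX$ of a finite extension of $L(t)$, independent of $n$, $\varepsilon$ and $S$, such that $\Phi^{k*}(\Mh_n/p^{1/p^k})$ comes from a vector bundle $\Fh_n$ on $Z=\eX'\otimes\Z/p$.}

For each chart, $H$ acts on $\bigcup R_n$ through a group $\Gamma_U\cong\Z_p\rtimes\Z_p$. The action on the reduced ring $R_n/\pi_n$ is trivial. So every $g\in\Gamma_U$ acts linearly and unipotently on $M_U/\pi_n$. As $g\pi_n/\pi_n\equiv1\bmod\pi_n$, we get $(g-1)^{ri}M_U\subset\pi_n^iM_U$ and therefore
\[
(g^{p^l}-1)M_U\subset(p,\pi_n^{\lfloor p^l/r\rfloor})M_U\;.
\]
Choose $l$ with $\lfloor p^l/r\rfloor v(\pi)\ge p^{h+4}$. The $p^l$-th powers generate an open subgroup of $\Gamma_U$. Let $H'\subset H$ be the group of elements which fix $t$ and map into this subgroup for every $U$. Let $\eX'$ be a regular model of $\Omega^{H'}$ dominating $\eX$, which exists by \cite{Li}.

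Choose local bases of the modules $M_U$, and let $f$ be an entry of a transition matrix. Then $v(gf-f)\ge p^{4-k}$ for $g\in H'$. Hence $f^{p^k}$ is $H'$-invariant modulo $p^5$. By the lemma of Ax, its class modulo $p$ lies in $\Oh_Z$ at the generic points of $Z$. A finite normal covering $\eX''$ of the regular surface $\eX'$ is flat. Therefore $(\Oh_{\eX''}/p)/\Oh_Z$ is locally free on $Z$ and has no embedded points. So $f^{p^k}\bmod p$ is a section of $\Oh_Z$, and these sections define $\Fh_n$.

\medskip\noindent{\bf IV} The scheme $Z$ is a projective Gorenstein curve over $\F_p$. Let $\omega_Z$ be its dualizing sheaf. Choose a finite morphism $\psi:Z\to\Pa^1_{\F_p}$ and put $\Ah=\psi^*\Oh(1)$. Choose $a$ such that $\Ah^{a-1}\otimes\omega_Z^{-1}(-D)$ is ample.

{\it Given $n$, let $\varepsilon$ be small enough, and let $\Fh$ be $\Fh_n$ or its dual. Then the global sections of $\Fh\otimes\Ah^a$ generate a subsheaf containing $t\Fh\otimes\Ah^a$.}

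By (\ref{flat}), (\ref{sandwich}) and normality, $\det\Mh_n\subset\varpi_n^{-2r^2-1}\Oh^+$. The elements of $S$ are sections of $\Mh_n(r\varepsilon D)$. The linear forms $\varpi_n^{2r^2+1}\det(s_1,\ldots,s_{r-1},\cdot)$ with $s_i\in S$ are sections of $\Mh_n^\vee(r\varepsilon D)$. Now apply (\ref{flat}) to the vertices of $\eX'$, which form finitely many orbits. For small $\varepsilon$, Cramer's rule shows that in both cases the sections generate at least $\varpi_n^{2r^2+2}$ times the stalk at each of these vertices. We may also assume that $\lambda=p^kr\varepsilon\le1$. Applying $\Phi^k$, we find that the sections of $\Fh(\lambda D)$ on $\bX$ generate at least $t$ times the stalk at the vertices of $\eX'$.

Let $\beta:\Fh\to\omega_Z\otimes\Ah^{1-a}$ be a homomorphism. It maps these sections to sections of $\omega_Z\otimes\Ah^{1-a}(\lambda D)$ on $\bX$. On the connected reduced special fibre of a semistable model, this line bundle has degree $\le0$ on all components and $<0$ on one of them. So it has no sections there, and by d\'evissage none modulo $p$. Thus $t\beta$ vanishes at the generic points of $Z$, and hence everywhere. By duality $t$ kills $H^1(Z,\Fh\otimes\Ah^{a-1})$.

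For a vector bundle $N$ on $\Pa^1$, the cokernel of $H^0(N)\otimes\Oh\to N$ embeds functorially into $H^1(N(-1))\otimes\Oh(-1)$. With $N=\psi_*(\Fh\otimes\Ah^a)$ the claim follows.

\medskip\noindent{\bf V} Let $\nu$ be $r$ times the number of components of $Z$. The local rings at the generic points of $Z$ are quotients of discrete valuation rings. So by {\bf IV} there are $\nu$ sections of $\Fh_n^\vee\otimes\Ah^a$ which generate at least $t$ times each generic stalk. They give a map
\[
\iota_n:\Fh_n\otimes\Ah^a\longrightarrow(\Ah^{2a})^{\oplus\nu}
\]
whose kernel is killed by $t$. The image of $H^0(Z,\Fh_n\otimes\Ah^a)$ is a subset of the {\it finite} set $H^0(Z,\Ah^{2a})^\nu$, which does not depend on $n$ or $\varepsilon$.

Fix more admissible values of $n$ than there are such subsets. Then fix $\varepsilon$ small enough for all of them, and one set $S$. There are $n<n'$ with the same image. By {\bf IV}, the formulas $t\,\iota_{n'}^{-1}\iota_n\,t$ and $t\,\iota_n^{-1}\iota_{n'}\,t$ define homomorphisms $\Fh_n\to\Fh_{n'}\to\Fh_n$, and their composition is $t^4$.

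Put $\delta=p^{h-n}$ and $q=p^{n'-n}$. Undoing $\Phi^{n-h}$ on $\bX$, we obtain maps
\[
\Mh_n/p^\delta\longrightarrow\Phi_q^*(\Mh_{n'}/p^\delta)\longrightarrow\Mh_n/p^\delta
\]
whose composition is a scalar of valuation $4\eta\delta$. By (\ref{sandwich}), multiplication by $\varpi_n^{2r}$ maps each of $\Mh_n$ and $\Mh_{n'}$ into the other, and $4r\,v(\varpi_n)\le\eta\delta$. We get a homomorphism $\Mh_{n'}/p^\delta\to\Phi_q^*(\Mh_{n'}/p^\delta)$ whose determinant divides $p^{5r\eta\delta}$. Since $10r\eta<1$, lemma \ref{lang} shows that $\hat E$ is trivial.
\end{proofof}

\section{The splitting theorem}

\begin{theorem}\label{split}
A vector bundle on $\bX$ is isomorphic to $\Oh(\lambda_1)\oplus\ldots\oplus\Oh(\lambda_r)$ for some $\lambda_i\in\Q$ if and only if it admits a continuous action of an open subgroup of $G_X$.
\end{theorem}

We use the structure of the Berkovich curve $Y^{\an}$ of $Y_{\C_p}$, for which we refer to \cite{BPR}. A point $y$ of type 2 has a smooth projective residue curve $C_y$, whose closed points are the directions at $y$. A semistable model $\Yh$ has a skeleton $\Sigma\subset Y^{\an}$. From now on its {\it vertices} are the points of $Y^{\an}$ given by the components of the special fibre. Let $Y(t)$ be the set of points at distance at most $t\in\Q$ from $\Sigma$. Its complement is a disjoint union of open discs. For a piecewise linear function $u$, let $\Delta u(y)$ be the sum of the outgoing slopes at $y$.

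Assume that $\Vh/p$ is defined over $\Yh$. It induces a bundle $\Vh|C_y$ for every $y$, which is trivial unless $y$ is a vertex. Hence there is a constant $C_0$ with the following property.

\begin{itemize}
\item[(E)] On a covering of $C_y$ of degree $d$, a line subbundle of the pullback of $\bigwedge^m\Vh|C_y$ has degree $\le C_0d$. It has degree $\le0$ if $y$ is not a vertex.
\end{itemize}

\begin{prop}\label{sub}
Let $V=\Vh[1/p]$ be a bundle of degree zero with a continuous action of $G=G_Y$, such that $\Vh/p^4$ is defined over a model $\Yh$ of $Y$. If $V$ is not trivial, it has a $G$-stable subbundle $W\neq0,V$ with $\deg W\ge0$.
\end{prop}

\begin{proof}
{\bf I} {\it Sections modulo $p^N$.} Let $b_m(N)$ be the largest integer $b\le N$ such that all exterior products of $m$ global sections of $\Vh/p^N$ vanish modulo $p^b$. It is non-decreasing in $N$.

Lift $\Vh/p^N$ to a bundle $\Eh$ on a model. Its generic fibre has degree zero, and so it contains a semistable subbundle of slope $\lambda\ge0$. By theorem \ref{alg} this subbundle becomes a sum of copies of $\Oh(\lambda)$ on $\bX$. Hence $\hat\Eh$ has a section which is not divisible by $p$, and $b_1(N)=0$.

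Let $m\ge1$ be the largest index for which $b_m(N)$ is bounded, say $b_m(N)<b$ for all $N$. For each $N\ge b$ choose a product $\omega_N=s_1\wedge\ldots\wedge s_m$ of sections of $\Vh/p^N$ which is non-zero modulo $p^b$.

Suppose that $m$ is the rank $r$ of $V$. By proposition \ref{line} we can identify $\det\Vh$ with an ideal of $\hO^+$ containing some $p^c$. For $N>b+c$ the image of $\omega_N$ in $\Oh^+/p^N$ is a constant of valuation less than $b+c$. Then $\omega_N$ divides $p^{b+c}$, and $V$ is trivial by lemma \ref{lift}. Therefore $m<r$, and $b_{m+1}(N)\to\infty$.

\medskip\noindent{\bf II} {\it A uniform bound.} The orbit of $\omega_N$ is finite. Thus $u_N=\min_{g\in G}v(g\omega_N)$ is a function on $Y^{\an}$ with values in $[0,N]$. It is piecewise linear and factors through the retraction onto a finite graph.

Let $y$ be of type 2 with $u_N(y)<N$. On a covering over which $\omega_N$ is defined, choose a point $y'$ above $y$ and $g$ with $v_{y'}(g\omega_N)=u_N(y)$. The leading term of $g\omega_N$ at $y'$ is a rational section of $\bigwedge^m\Vh|C_{y'}$. It spans a line subbundle $\ell$, and its orders of vanishing are the slopes of $v(g\omega_N)$ at $y'$. These bound the slopes of $u_N$ from above. Pullback to $y'$ multiplies $\Delta u_N$ by $[C_{y'}:C_y]$, so that
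\begin{equation}\label{lap}
\Delta u_N(y)\le\deg\ell\,/\,[C_{y'}:C_y]\;.
\end{equation}
By (E) we get $\Delta u_N\le C_0$ at the vertices and $\Delta u_N\le0$ elsewhere. This is also true where $u_N=N$.

Summing over a disc shows that all slopes pointing away from $\Sigma$ are non-negative. In particular the minimum of $u_N$, which is less than $b$, is attained on $\Sigma$. Moreover all slopes are bounded by the total positive mass of $\Delta u_N$. Hence there is an integer $C$, independent of $N$, such that
\begin{equation}\label{lip}
u_N\le C(1+t)\quad\mbox{on }Y(t)\;.
\end{equation}

\medskip\noindent{\bf III} {\it Limit subspaces.} Fix an integer $t$ and put $e=C(1+t)$. For $N>e$ let $\mathbf R_N\subset\bX$ be the set on which the coordinates of all $g\omega_N$ generate an ideal containing $p^e$. It is open, quasi-compact and $G$-stable. By (\ref{lip}) it contains the points of type 2 above $Y(t)$.

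Locally on $\mathbf R_N$, one coordinate of one $g\omega_N$ divides all the others. Lifts of $gs_1,\ldots,gs_m$ then span, after saturation, a subbundle $\Wh$ of $\Vh$ of rank $m$, and they generate at least $p^e\Wh$. Every global section $s$ of $\Vh/p^N$ satisfies $s\wedge g\omega_N\equiv0\bmod p^{b_{m+1}(N)}$. Hence $s$ lies in $\Wh+p^{b_{m+1}(N)-e}\Vh$. If $\Wh'$ is a second such local subbundle, formed for some $N'\ge N$, it follows that
\[
\Wh'\equiv\Wh\bmod p^{b_{m+1}(N)-2e}\;.
\]
Therefore the stalks at a point $z$ of type 2 converge, for $N\to\infty$, to a direct summand $W_z$ of the completed stalk of $\Vh$. We have $W_{gz}=gW_z$, and we have proved the following.

\begin{itemize}
\item[(F)] For all $n$ and $t$ there is a $G$-stable subbundle of $\Vh/p^n$ on a $G$-stable quasi-compact open set which contains the points $z$ of type 2 above $Y(t)$, and its stalk at each of these points is $W_z/p^n$.
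\end{itemize}

\noindent{\bf IV} {\it Local degrees.} By (F) and lemma \ref{ax}, the reduction of $W_z$ is defined over the function field of $C_y$, where $y$ is the image of $z$. It gives a subbundle of $\Vh|C_y$, whose degree $\delta(y)$ is an {\it integer}. If $y$ is not a vertex, then $\delta(y)\le0$, with equality exactly when this subbundle of the trivial bundle is constant.

Let $\Gamma\supset\Sigma$ be a finite connected graph whose ends are of type 2. It lies in some $Y(t)$. For large $N$, inequality (\ref{lap}) says that $\Delta u_N(y)\le\delta(y)$ at all $y\in\Gamma$ of type 2. The sum of $\Delta u_N$ over $\Gamma$ is the sum of the slopes leaving $\Gamma$, which is non-negative. So $\sum_{y\in\Gamma}\delta(y)\ge0$ for all $\Gamma$. By integrality, $\delta(y)=0$ for all but finitely many $y$, and
\begin{equation}\label{sum}
\sum_y\delta(y)\ge0\;.
\end{equation}

\medskip\noindent{\bf V} {\it Extension.} Fix $n$. We show that the $W_z/p^n$ are the stalks of a subbundle of $\Vh/p^n$ on all of $\bX$.

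Choose a covering $Y'$ of $Y$ and a semistable model $\Yh'$ over which $\Vh/p^{n+3}$ is defined. We may assume that its vertices include all points above the vertices of $\Yh$ and above the $y$ with $\delta(y)\ne0$. Let $\Sigma'$ be its skeleton and let $t>n+1$. The set $Y'(t)$ maps into some $Y(t')$. So (F) and lemma \ref{ax} give a subbundle $\Wh^t$ of $\Vh/p^n$ on a quasi-compact open subset of $Y'^{\ad}$, with the prescribed stalks on $Y'(t)$.

Since $\Wh^t$ comes from a model, it is defined and has constant reduction on all but finitely many of the discs in the complement of $Y'(t)$. Call the exceptional discs {\it holes}. By {\bf IV}, the reduction of $\Wh^t$ is constant on the residue curve of every point outside the holes which is not a vertex.

Each hole lies in a closed disc $\mathbb D$ whose boundary point has distance $t-n$ from $\Sigma'$. Two such discs are equal or disjoint. Let $\mathbb D^*$ be $\mathbb D$ minus its holes. The module $\Vh/p^n$ is free on $\mathbb D$, and $\Wh^t$ has constant reduction on the connected affinoid $\mathbb D^*$. After a constant change of basis, $\Wh^t$ is therefore the graph of a matrix $f$ over $\Oh^+/p^n$ on $\mathbb D^*$ with reduction zero. The semistable models of $\mathbb D^*$ have arithmetic genus zero, so $H^1(\mathbb D^*,\Oh^+)=0$. Thus $f$ lifts to a matrix of analytic functions of norm less than $1$.

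Write $f=f_0+\sum f_i$ for its Mittag-Leffler decomposition, where $f_0$ is analytic on $\mathbb D$ and $f_i$ is the principal part at the $i$-th hole. All terms have norm less than $1$ on $\mathbb D^*$. The radius of a hole is $p^{-n}$ times that of $\mathbb D$. Hence $f\equiv f_0\bmod p^n$ outside those residue classes of $\mathbb D$ which contain a hole. So the graphs of the matrices $f_0$ glue with the restriction of $\Wh^t$ to the complement of these residue classes.

We obtain a subbundle $\Wh_{n,t}$ on all of $Y'^{\ad}$. It has the prescribed stalks on $Y'(t-n)$, and it has constant reduction on every closed disc disjoint from $\Sigma'$. Two of the $\Wh_{n,t}$ agree on $Y'(1)$. On a closed disc whose boundary point has distance $1$ from $\Sigma'$, they are graphs of matrices which agree at the boundary point. By the maximum principle they agree on the disc. Thus $\Wh_n=\Wh_{n,t}$ is independent of $t$, and it has the prescribed stalk at every point of type 2.

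A subbundle is determined by these stalks. Therefore the $\Wh_n$ are compatible and $G$-stable. Their limit gives a $G$-stable subbundle $W$ of rank $m$. Its degree is $\sum\delta(y)/\deg Y$, which is non-negative by (\ref{sum}).
\end{proof}

\begin{proofof} {\bf theorem \ref{split}}
A sum of bundles $\Oh(\lambda_i)$ has a continuous action of $G_X$. By proposition \ref{line}, the sum of its terms of largest degree is stable under every semilinear action. We call it the top part.

For the converse we use induction on the rank, starting with proposition \ref{line}. Twisting by some $\Oh(\lambda)$ and shrinking the group, we may assume that we are in the situation of proposition \ref{sub}. Let $W$ be a $G$-stable subbundle. By lemma \ref{ax}, the module $(W\cap\Vh)/p$ comes from a model of $Y$. So $\deg Y\cdot\deg W$ is an integer, and it is bounded above by (E). Choose $W\ne0$ of maximal slope $\lambda$, and of minimal rank among these.

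If $W=V$, then $V$ is trivial by proposition \ref{sub}. Otherwise $W$ and $V/W$ split by induction. Since $\lambda$ is maximal, $W$ equals its top part and is a sum of copies of $\Oh(\lambda)$. The preimage in $V$ of the top part of $V/W$ has slope at most $\lambda$. So all summands of $V/W$ have degree at most $\lambda$. By proposition \ref{line} we have $V\cong W\oplus V/W$.
\end{proofof}

On the curve of Fargues and Fontaine, no group action is needed for the classification of bundles. On $\bX$ it cannot be dispensed with.

\begin{prop}\label{example}
There is a vector bundle of rank two on $\bX$ which is not a direct sum of line bundles.
\end{prop}

\begin{proof}
Choose a non-constant $T\in\Omega$ and compatible roots $T^{1/p^j}$. The series $f=\sum_{j\ge1}p^jT^{1/p^j}$ is a section of $\hO^+$ on $\{|T|\le1\}$. Glue the free module with basis $e_1,e_2$ on this set to the free module with basis $s,s'$ on $\{|T|\ge1\}$ by
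\[
s=Te_1+fe_2\;,\qquad s'=T^{-1}e_2\;.
\]
The resulting bundle $V$ has trivial determinant, and $s$ is a non-zero global section which vanishes above $T=0$. So $V$ is not trivial.

Suppose that $V\cong\Oh(\lambda)\oplus\Oh(-\lambda)$ with $\lambda>0$. Then $s$ lies in the first summand. Near a point above $T=0$, one of $T$ and $f$ must therefore divide the other in $\hO$. The group fixing all $T^{1/p^j}$ permutes the points above $T=0$ transitively. Hence $|f|\le C|T|$ holds wherever $|T|$ is small, or else $|T|\le C|f|$ does.

The first is impossible, since $v(f)\le1+v(T)/p$ above the Gauss points of discs around $0$. For the second, let $J>j$. By its Newton polygon, the $J$-th partial sum of $f$ has a zero with $v(T)=p^{j+1}/(p-1)$. At this point $v(f)>J$. Letting $J$ grow for a fixed large $j$ gives a contradiction.
\end{proof}

\section{Representations and \'etale parallel transport}

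Recall that an equivariant bundle is a bundle on $\bX$ with a continuous action of $G_X$. It is {\it semistable} if no $G_X$-stable subbundle has larger slope. The sections of a lattice define a Banach norm on $H^0(\bX,V)$. Put
\[
M(V)=\bigoplus_{\lambda\in\Q}H^0(\bX,V(\lambda))\;,\qquad B=M(\hO)\;.
\]
An action on a finite free graded $B$-module is called continuous if it is so on each homogeneous component.

\begin{theorem}\label{equiv}
{\bf a} The functor $M$ is a tensor equivalence from equivariant bundles to finite free graded $B$-modules with a continuous semilinear $G_X$-action.\\
{\bf b} The functor $H^0(\bX,\cdot)$ is a tensor equivalence from semistable equivariant bundles of degree zero to continuous representations of $G_X$ on finite dimensional $\C_p$-vector spaces.\\
{\bf c} The functor $E\mapsto\hat E$ from vector bundles on $X_{\C_p}$ to equivariant bundles is fully faithful. If $\lambda_1,\ldots,\lambda_r$ are the Harder--Narasimhan slopes of $E$ with multiplicities, then $\hat E\cong\bigoplus\Oh(\lambda_i)$ as a bundle on $\bX$.
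\end{theorem}

\begin{proof}
We have $\Hom(\Oh(\lambda),\Oh(\mu))=B_{\mu-\lambda}$. So $M$ is a tensor equivalence between split bundles and finite free graded $B$-modules, and semilinear actions correspond. On either side, continuity means that $gs\to s$ as $g\to1$ for the members $s$ of a homogeneous basis. Hence {\bf a} follows from theorem \ref{split}. By proposition \ref{line}, a split equivariant bundle is semistable exactly when all its summands have the same degree. This gives {\bf b}.

For {\bf c}, let $\Eh$ extend $E$ to a semistable model $\eX$ of $X$. A morphism between semistable models of $X$ contracts trees of rational curves. Hence the direct image of $\Oh_X^+/p^n$ on $\eX$ is $\Oh_{\eX_n}$. By lemma \ref{ax}, the invariant sections of $\hat\Eh$ over an open subset of the special fibre are therefore the sections of $\Eh$ on the formal completion. By GAGA the functor is fully faithful.

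Let $\Wh\subset\hat\Eh$ be a $G_X$-stable subbundle. By lemma \ref{ax} we may assume that $\Wh/p$ comes from $\eX$. Then $\Wh$ is locally on $\eX$ the graph of an invariant matrix. So it comes from a formal subbundle, and hence from a subbundle of $E$. Thus the filtration of $\hat E$ by the degrees of its summands descends to $E$. Its quotients are semistable with decreasing slopes, so it is the Harder--Narasimhan filtration.
\end{proof}

\begin{rem}
The representations in {\bf b} need not factor through the fundamental group of any open subset of $X$. For instance, let $\chi_i:G_{\Pa^1}\to\Z_p$ be the Kummer character of $T-i$. Then the character $(1+p^2)^{\sum p^i\chi_i}$ is ramified at all positive integers.
\end{rem}

A point $\tilde x\in\varprojlim Y(\C_p)$ defines a fibre $V_{\tilde x}$ of any bundle $V$ on $\bX$. The group $G_X$ permutes the points $\tilde x$ above $x\in X(\C_p)$ transitively, and the stabilizers are the inertia groups. We call an equivariant bundle $V$ {\it unramified} over a non-empty open set $U\subset X$ if these groups act trivially on $V_{\tilde x}$ for all $x\in U(\C_p)$. The fibres above $x$ are then canonically one vector space $V_x$. For example $\hat E$ is unramified over $X$, and $\hat E_x=E_x$.

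\begin{theorem}\label{transport}
Let $V$ be a semistable equivariant bundle of degree zero which is unramified over $U$. Then $x\mapsto V_x$ extends to a continuous representation $\rho_V$ of the \'etale fundamental groupoid $\Pi_1(U)$. It is functorial in $V$ and commutes with tensor products, duals, internal homs, pullbacks and Galois conjugation. For $V=\hat E$, where $E$ has potentially strongly semistable reduction of degree zero, it is the parallel transport of \cite{DW1}.
\end{theorem}

\begin{proof}
Since $V$ is trivial on $\bX$, the evaluation maps $\mathrm{ev}_{\tilde x}:H^0(\bX,V)\to V_x$ are isomorphisms. They satisfy $\mathrm{ev}_{g\tilde x}=\mathrm{ev}_{\tilde x}\circ g^{-1}$. The inertia groups over $U$ therefore act trivially on $H^0(\bX,V)$. So does the closed subgroup $N$ which they generate, the kernel of $G_X\to\pi_1(U)$.

For an \'etale path $\gamma$ from $x$ to $x'$ in $U$, choose lifts $\tilde x$ and $\tilde x'$ which correspond under $\gamma$ in every covering \'etale over $U$. Set
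\[
\rho_V(\gamma)=\mathrm{ev}_{\tilde x'}\circ\mathrm{ev}_{\tilde x}^{-1}\;.
\]
Any other choice has the form $(g\tilde x,gh\tilde x')$ with $h\in N$, and it gives the same map. The formula respects composition, and it is continuous in $\gamma$ by theorem \ref{equiv}. The compatibilities hold because they hold for global sections of trivial bundles and their values.

If $\Eh/p^n$ becomes trivial on a semistable model $\Yh$, then its sections on $\bX$ are its sections on $\Yh_n$. Our formula is then the definition in \cite{DW1}, \S\,3. The remaining cases there are determined by pullback to coverings and restriction to open subsets.
\end{proof}

Finally we return to \'etale coverings. Let $\tX$ be defined like $\bX$, but using only the coverings which are \'etale over $X$. Because the coverings in (B) are \'etale, lemma \ref{lift} holds on $\tX$ with the same proof. If $X$ has positive genus, then $\tX$ is perfectoid by \cite{B+}, \S\,5. In particular the maps $\Phi^k:\Oh^+/p^{1/p^k}\to\Oh^+/p$ are isomorphisms on $\tX$.

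\begin{theorem}\label{etale}
Let $X$ have positive genus and let $E$ be any vector bundle on $X_{\C_p}$, with Harder--Narasimhan slopes $\lambda_1,\ldots,\lambda_r$. Then $E$ is a direct sum of line bundles on $\tX$. More precisely, there are a finite \'etale covering $\alpha:Y\to X$, a model $\Yh$, an extension $\Eh$ of $\alpha^*E$ to $\Yh_\eo$ and line bundles $\Lh_i$ on $\Yh$ of generic degree $\lambda_i\deg\alpha$ with the following property. For every $n$ there is a morphism of models $\pi:\Zh\to\Yh$, finite \'etale on the generic fibres, such that
\[
\pi^*\Eh\cong\pi^*\Lh_1\oplus\ldots\oplus\pi^*\Lh_r\quad\mbox{on }\Zh_n\;.
\]
If $E$ is semistable of degree zero, the $\Lh_i$ can be taken trivial.
\end{theorem}

\begin{proof}
First let $E$ be semistable of degree zero, with some extension $\Eh'$. Choose a basis of $H^0(\bX,\hat E)$ inside $\hat\Eh'$. Its determinant divides some $p^b$. The action on these sections factors through $\pi_1(X)$. So they are invariant modulo $p^{b+4}$ under $G_Y$ for an \'etale covering $Y$. By lemma \ref{ax} they come from $Y^{\ad}$ modulo $p^{b+1}$. Lemma \ref{lift} {\bf b} shows that $E$ is trivial on $\tX$.

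Next, let $\lambda>0$ be rational. Choose an \'etale covering $Y$ and $k$ such that $p^k\lambda\deg Y$ is an integer which is at least twice the genus of $Y$. A line bundle of this degree extends to a globally generated line bundle on a model. Modulo $p$ the latter is $\Phi^{k*}$ of a globally generated invertible $\Oh^+/p^{1/p^k}$-module on $\tX$. Lifting this module to a model gives a line bundle of degree $\lambda$ on $\tX$ to which lemma \ref{lift} {\bf a} applies.

Now let $E$ be arbitrary, with Harder--Narasimhan quotients $E_1,\ldots,E_s$ of decreasing slopes. On an \'etale covering choose line bundles $L_i$ of the same slopes, such that each $L_i\otimes L_{i+1}^{-1}$ is of the kind just constructed. By the first paragraph $E_i$ is a sum of copies of $L_i$ on $\tX$. By lemma \ref{lift} {\bf a}, the extensions of $L_j$ by $L_i$ split on $\tX$ for $i<j$. Hence $E$ is the direct sum of the $E_i$ on $\tX$.

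Extend the line bundles to a model and list them with multiplicities as $\Lh_1,\ldots,\Lh_r$. After scaling we have $p^b\hat\Eh'\subset\bigoplus\hat\Lh_i\subset\hat\Eh'$ on $\tX$ for some $b$. Modulo $p^{b+1}$ the second inclusion comes from a model $\Yh$ of an \'etale covering. Its local lifts generate a vector bundle $\Eh\subset\Eh'$ on $\Yh_\eo$ with $\hat\Eh=\bigoplus\hat\Lh_i$. Modulo each $p^n$ this identity comes from a model $\Zh$ of a further \'etale covering.
\end{proof}

\end{document}
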